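\documentclass[12pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\e}{\mathbf e}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}

\begin{document}

\title{\bf On the Sum of a Prime and a Smooth Square-free Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that each integer $n>2$ is a prime plus a square-free number whose prime factors are all at most $\exp(C(\log n)^{1/2}(\log\log n)^2)$, where $C$ is an absolute constant.
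\end{abstract}

\section{Introduction}

A positive integer is called $y$-smooth if none of its prime factors exceeds $y$, and square-free if none of them is repeated. In 1931, Estermann \cite{estermann} found an asymptotic formula for the number of solutions of
$$n=p+s,\qquad p\text{ prime},\quad s\text{ square-free},$$
and Dudek \cite{dudek} later showed that there is a solution for every $n>2$. Subsequent work has asked how far $s$ can be restricted. Francis and Lee \cite{francislee} and Hathi and Johnston \cite{hathijohnston} made $s$ coprime to a given integer. For even $n$, Li and Shen \cite{lishen} have used the recently announced proof of the generalised Riemann hypothesis to show that $s$ can always be taken to have at most two prime factors.

Here we restrict the size of the prime factors of $s$. For a fixed shift this is an old problem. Baker and Harman \cite{bakerharman} found infinitely many $p$ for which $p-1$ is $p^{0.2961}$-smooth, Lichtman \cite{lichtman} lowered the exponent to $0.2844$, and in 2026 OpenAI \cite{oaismooth,oaipd} reached every fixed positive exponent. Less is known when the shift is as large as the summands. For instance, in the problem of writing $n$ as a sum of two smooth numbers, the recent theorem of Jain \cite{jain} allows one summand to have prime factors as large as $n^{0.244}$. We know of no earlier result which makes $n-p$ an $n^{o(1)}$-smooth number for every large $n$, even without the square-free condition. Our aim is the following strengthening of Dudek's theorem.

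\begin{thm}\label{main}
There is an absolute constant $C$ such that every integer $n>2$ is the sum of a prime and a square-free number $s$ having no prime factor greater than
$$\exp\big(C(\log n)^{1/2}(\log\log n)^2\big).$$
If $n$ is sufficiently large, then each of the values $\mu(s)=1$ and $\mu(s)=-1$ occurs in at least $n\exp(-(\log n)^{1/2})$ such representations.
\end{thm}

We use one recent result, the quasi-Riemann hypothesis proved in the preprint \cite[Theorem 1.1]{oaiqrh} (see also \cite{liu}): for every Dirichlet character $\chi$,
\begin{equation}\label{qrh}
L(z,\chi)\neq0\qquad\text{when }\operatorname{Re}z>7/8.
\end{equation}
Most of the work goes into a bilinear estimate, whose plan comes from \cite[Section 3]{oaipd}. There Cauchy's inequality leads to a determinant equation, which is multiplied by an auxiliary product of small primes. Major arcs and thin lattices are removed, and what remains is bounded by the trace of a high power of a matrix, following Helfgott and Radziwi\l\l{} \cite{hr} and Pilatte \cite{pilatte}.

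We add two ideas. First, our determinants are multiples of $n$, and we sort the solutions among lattices of index $n$. Secondly, we give $s$ one further prime factor $q$, far larger than the product of its small ones, and use only the randomness supplied by $q$. The analysis of closed walks can then be replaced by a bound for a random submatrix, in the spirit of Rudelson and Vershynin \cite{rv}. This lets us save nearly $\exp((\log n)^{1/2})$, where \cite{oaipd} saves a fixed power of the logarithm.

One expects Theorem \ref{main} to hold with a power of $\log n$ as the bound. This would be best possible apart from the exponent. Indeed, let $n$ be the square of the product of the primes up to $x\ge3$. Then $n-1$ is composite, and a square-free $x$-smooth $s>1$ would force $p\le x$ and $s\le n^{1/2}$. So $s$ must have a prime factor exceeding $x\sim\frac12\log n$. We have not been able to reach a power of $\log n$. To save a factor $e^K$ we need an auxiliary product of about $K^2$ primes which is smaller than $n$, and so our argument stops at the exponent $1/2$.

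\section{The Proof}

\subsection{The Setup}

Until the final paragraph, $n$ is sufficiently large. Implied constants are absolute unless a subscript says otherwise. We write $\e(x)=e^{2\pi ix}$, and $\tau,\tau_3$ for the usual divisor functions. Put
$$L=\log n,\qquad K=\Big\lfloor\frac{L^{1/2}}{10^9\log L}\Big\rfloor,\qquad J=10^7K^2,\qquad Q=L^{10000K},$$
$$T=n^{1/100},\qquad W=L^{10J}Q^2,\qquad N=\lceil 8K^{-1}\log W\rceil .$$
Then $\log Q\le L^{1/2}$. Since $\log W\le2\cdot10^8K^2\log L$ and $N\le2\cdot10^9K\log L$, we also have
\begin{equation}\label{budget}
W^2Q^{7N}\le T.
\end{equation}

We shall take $s=aqh$, with the three factors chosen as follows. Let $\cP$ be the set of primes in $(L^3,L^{10}]$ which do not divide $n$, and put
$$V=\sum_{p\in\cP}\frac1p=\log\frac{10}3+o(1)>1,\qquad \sigma=\frac{V^K}{K!}.$$
The products of $K$ distinct primes of $\cP$ have reciprocal sum at least $(V-KL^{-3})^K/K!\gg\sigma$. Hence there is an $A$, with $L^{3K}/2\le A\le Q^{1/1000}$, such that the set $\cA$ of these products lying in $(A,2A]$ satisfies $|\cA|\gg\sigma A/L$.

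Let $\cQ$ be the set of primes in $(Q,2Q]$ which do not divide $n$. The letters $q,q'$ always denote members of $\cQ$.

Let $u$ be either $\lfloor K/(3\log L)\rfloor$ or the preceding integer. Let $h_0$ be $1$ for even $n$ and $2$ for odd $n$, and define $y$ by $8h_0AQy^u=n$. Thus
\begin{equation}\label{ysize}
\log y\sim L/u\asymp L^{1/2}(\log L)^2 .
\end{equation}
Divide $(y/2,y]$ into $u$ intervals of equal length. By the prime number theorem, each contains at least $y/L^2$ primes not dividing $n$. Let $\cH$ consist of the numbers $h_0p_1\cdots p_u$ formed by taking one such prime from each interval.

Now let $\cN$ be the set of products $aqh$ with $a\in\cA$, $q\in\cQ$ and $h\in\cH$. These products are distinct, square-free, $y$-smooth, coprime to $n$ and at most $n/2$. They all have the same value of $\mu$, which we may prescribe by our choice of $u$. Their number is
\begin{equation}\label{Xsize}
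X=|\cN|\gg\sigma nL^{-2-2u}\ge\sigma nL^{-2}e^{-2K/3}.
\end{equation}
In particular $X=n^{1-o(1)}$. We seek a lower bound for
$$R(n)=\sum_{s\in\cN}\Lambda(n-s).$$
Put $\lambda(k)=\sum_{l\mid k,\,l>T}\Lambda(l)$, so that $0\le\lambda(k)\le\log k$. Vaughan's identity \cite[Chapter 24]{davenport} gives $R(n)=\Sigma_1+\Sigma_2+\Sigma_3$, where
\begin{align*}
\Sigma_1&=\sum_{d\le T}\mu(d)\sum_{\substack{s\in\cN\\ d\mid n-s}}\log\frac{n-s}d,\\
\Sigma_2&=-\sum_{d,l\le T}\mu(d)\Lambda(l)\sum_{\substack{s\in\cN\\ dl\mid n-s}}1,\\
\Sigma_3&=\sum_{s\in\cN}\ \sum_{\substack{dk=n-s\\ d,k>T}}\mu(d)\lambda(k).
\end{align*}
The first two sums supply the main term, and we shall show that $\Sigma_3=o(X)$.

\subsection{Arithmetic estimates}

We need two standard consequences of (\ref{qrh}), which are derived just as under the Riemann hypothesis (see \cite[Chapter 13]{mv}). If $\chi$ has modulus at most $n^2$, then
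\begin{align}
\sum_{p\le t}\chi(p)&\ll t^{7/8}L^2&&(\chi\text{ non-principal},\ 1\le t\le n),\label{primes}\\
\sum_{d\le t}\mu(d)\chi(d)&\ll_\epsilon n^\epsilon t^{9/10}&&(t\ge1).\label{mobius}
\end{align}

Let $\chi$ be a non-principal character modulo $d\le T^2$, and let $i\ge0$. By (\ref{primes}) and partial summation, the sum of $\chi(p)(p/y)^i$ over the primes $p\nmid n$ in any one of our $u$ intervals is at most $y^{9/10}$ in absolute value, uniformly in $i$. Therefore
$$\sum_{s\in\cN}\chi(s)(s/n)^i\ll2^{-i}AQn^{9/10}.$$
Let $\phi(s)$ be either $1$ or $\log(n-s)=L-\sum_{i\ge1}(s/n)^i/i$. For $(d,n)=1$, orthogonality gives
$$\sum_{\substack{s\in\cN\\ d\mid n-s}}\phi(s)=\frac1{\varphi(d)}\sum_{\substack{s\in\cN\\(s,d)=1}}\phi(s)+O(n^{0.91}),$$
while the left side is empty if $(d,n)>1$. Hence $\Sigma_1+\Sigma_2=\sum_{s\in\cN}\Theta(s)+O(n^{0.94})$, where
$$\Theta(s)=\sum_{\substack{d\le T\\(d,ns)=1}}\frac{\mu(d)}{\varphi(d)}\log\frac{n-s}d-\sum_{\substack{d,l\le T\\(dl,ns)=1}}\frac{\mu(d)\Lambda(l)}{\varphi(dl)}.$$

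Let $\chi_0$ be the principal character modulo $ns$. For $l$ coprime to $ns$, put $f_l(d)=\mu(d)\chi_0(d)\,d\varphi(l)/\varphi(dl)$. Then $f_l=(\mu\chi_0)*g_l$, where $g_l$ is multiplicative and, for $k\ge1$, the value $g_l(p^k)$ is $-1/(p-1)$ if $p\nmid nsl$ and $0$ otherwise. As $\sum|g_l(d)|d^{-9/10}\ll1$, the bound (\ref{mobius}) holds for $f_l$ too. So the series
$$F_l(z)=\sum_df_l(d)d^{-z}=L(z,\chi_0)^{-1}\sum_dg_l(d)d^{-z}$$
converges for $\operatorname{Re}z>9/10$, and $F_l(1)=0$. We may complete the sums over $d$ in $\Theta(s)$ with a total error $O_\epsilon(n^\epsilon T^{-1/10})$. This gives
$$\Theta(s)=F_1'(1)+o(1)=\frac{ns}{\varphi(ns)}\prod_{p\nmid ns}\Big(1-\frac1{(p-1)^2}\Big)+o(1).$$
Since $ns$ is even, the main term is at least $2\prod_{p>2}(1-(p-1)^{-2})>1.3$. Thus
\begin{equation}\label{sigma12}
\Sigma_1+\Sigma_2\ge1.2X.
\end{equation}

We next prepare $\Sigma_3$. Let $T\le M\le n^{1/2}$. We call a Dirichlet convolution $c=\alpha*\beta$ \emph{admissible} if the complex sequences $\alpha,\beta$ are bounded by $1$, are supported on the integers coprime to $n$ in $(M,2M]$ and $[1,n/M]$ respectively, and
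\begin{equation}\label{adm}
\Big|\sum_{\substack{j\le t\\ j\equiv i\ (\mathrm{mod}\ r)}}c(j)\Big|\le\frac nQ\qquad\text{for all }t,i\text{ and all }r\le Q.
\end{equation}
Such a $c$ is supported on $[1,2n]$ and satisfies $|c|\le\tau$.

Separate the terms of $\Sigma_3$ with $d\le n^{1/2}$ from the rest, in which $k\le n^{1/2}$. Divide the range of $d$ in the first case, and of $k$ in the second, into dyadic intervals. Then $\Sigma_3/L$ becomes a sum of $O(L)$ expressions
\begin{equation}\label{piece}
\sum_{s\in\cN}c(n-s),\qquad c=\alpha*\beta,
\end{equation}
where $\alpha,\beta$ are real and have the size and support just described. One of them is $\mu$ restricted to the integers coprime to $n$ in an interval, and the other is supported on $[1,n/T]$.

The bound (\ref{mobius}) also holds for the sum of $\mu(d)$ over the integers coprime to $n$ in any class $i$ modulo $r\le Q^2$: take out the factor $(i,r)$ and use characters. So for $r\le Q^2$ the sum in (\ref{adm}) is
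$$\ll_\epsilon rn^\epsilon\sum_{k\le n/T}(n/k)^{9/10}\ll Q^2n^{1+\epsilon}T^{-1/10},$$
and is therefore at most $n/Q^2$. It follows that, for each $c$ in (\ref{piece}) and each character $\psi$ of modulus at most $Q$, the sequence $c\psi=(\alpha\psi)*(\beta\psi)$ is admissible.

\subsection{The bilinear sum}

We shall deduce our bound for $\Sigma_3$ from the following estimate, which is proved in the next two subsections.

\begin{prop}\label{key}
Let $1\le B\le Q^{1/1000}$ and $1\le D\le L^{10J}$. Let $\cB\subset(B,2B]$ and $\cD\subset(D,2D]$ be non-empty sets of integers with all their prime factors in $\cP$. Let $\cS=\{db:d\in\cD,\ b\in\cB\}$, suppose that no member of $\cS$ has more than $\kappa$ such representations, and put $\Delta=1+\kappa|\cB|/B$. If $c$ and $c'$ are admissible with the same $M$, then
\begin{equation}\label{keysum}
\sum_{\substack{b,b'\in\cB\\(b,b')=1}}\ \sum_{q\ne q'}\ \sum_{bq(n-j)=b'q'(n-j')}c(j)c'(j')\ll e^KL\Delta^{1/2}\frac{|\cS|}{|\cD|}\,Qn .
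\end{equation}
\end{prop}

For $c$ as in (\ref{piece}), we claim that
\begin{equation}\label{variance}
\sum_{h\in\Z}\Big(\sum_{a\in\cA}\sum_{q}c(n-aqh)\Big)^2\ll\sigma^2AQnL^3e^{-2K}.
\end{equation}
Expand the square, with variables $a,q,a',q'$. Shiu's theorem \cite{shiu} shows that the sum of $\tau(j)^2$ over $j\le2n$ in a reduced class modulo $r\le n^{1/2}$ is $O(nL^3/r)$. So each quadruple contributes $O(nL^3/(AQ))$. Those with $q=q'$ give $O(AnL^3)$, which is acceptable because $Q\sigma^2\ge QK^{-2K}\ge e^{2K}$.

Sort the other terms by $g=(a,a')$. If $g$ has $i$ prime factors, then $g\ge L^{3i}$. Put $K'=K-i$, $B=A/g$ and $\cB=\{b:gb\in\cA\}$. We have
\begin{equation}\label{Bsize}
|\cB|\le2B\frac{V^{K'}}{K'!},\qquad\frac{V^{K'}}{K'!}\le\sigma K^i\le\sigma g^{1/6}.
\end{equation}
The number of pairs $a,a'$ with $g>e^{3K}$ is therefore
$$\ll\sigma^2A^2\sum_{g>e^{3K}}g^{-5/3}\ll\sigma^2A^2e^{-2K},$$
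and their contribution is also acceptable.

Now fix $g\le e^{3K}$, and write $a=gb$, $a'=gb'$. As $b'q'$ is coprime to $gbq$, there is an integer $h$ with $j=n-a'q'h$ and $j'=n-aqh$ precisely when
$$bq(n-j)=b'q'(n-j')\qquad\text{and}\qquad j\equiv n\pmod g.$$
We detect the congruence with characters $\psi$ modulo $g$. The contribution of $g$ is then bounded by an average of the absolute values of the sums (\ref{keysum}) formed with $c\psi$ and $c$.

It remains to choose $\cD$. Let $\Psi_k$ be the reciprocal sum of the integers that are products of $k$ primes of $\cP$, repetition being allowed. For $1\le k\le L$ and $x=k/V$,
$$\frac{V^k}{k!}\le\Psi_k\le x^{-k}\prod_{p\in\cP}\Big(1-\frac xp\Big)^{-1}\ll\Big(\frac{eV}k\Big)^k.$$
Take for $\cD$ the products of $J$ primes of $\cP$ in a range $(D,2D]$, chosen so that $|\cD|\gg D\Psi_J/L$. We have $|\cS|\le4BD\Psi_{J+K'}$, and we may take $\kappa=\binom{J+K'}{K'}$. By Stirling's formula, (\ref{Bsize}) and $J\ge K^2$,
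$$\frac{|\cS|}{|\cD|}\ll BL^2\Big(\frac{eV}J\Big)^{K'},\qquad\Delta^{1/2}\ll\frac{(2JV)^{K'/2}}{K'!}.$$
Our choice of $J$ ensures that $(2e^2V/J)^{K'/2}\le e^{-6K'}V^{K'}/K'!$. So by Proposition \ref{key} the contribution of $g$ is
$$\ll e^{K-6K'}\Big(\frac{V^{K'}}{K'!}\Big)^2BQnL^3\le e^{-5K}\sigma^2AQnL^3\,\frac{(e^6K^2)^i}g .$$
The last fraction is at most $1$, and summing over $g\le e^{3K}$ proves (\ref{variance}).

Since $|\cH|\le n/(AQ)$, Cauchy's inequality now bounds (\ref{piece}) by $O(\sigma nL^{3/2}e^{-K})$. Hence
\begin{equation}\label{sigma3}
\Sigma_3\ll\sigma nL^4e^{-K}.
\end{equation}

\subsection{A matrix estimate}

We keep the notation of Proposition \ref{key}, and use freely that $B,L\le Q^{1/1000}$. Let $\|x\|_{\mathbb T}$ be the distance from $x$ to the nearest integer, and put $H=Q^{1/100}$. Let $\mathfrak M$ be the set of $\theta\in[0,1]$ with $\|r\theta\|_{\mathbb T}\le H/Q$ for some positive integer $r\le H$, and let $\mathfrak m$ be its complement. For $\nu\in\Z$ define
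$$E(\nu)=\int_{\mathfrak m}\e(\theta\nu)\,d\theta=1_{\nu=0}-\int_{\mathfrak M}\e(\theta\nu)\,d\theta .$$
The function $E$ is real, even and bounded by $1$, and $\mathfrak M$ has measure at most $2H^2/Q$.

For $Z_1,Z_2>0$, give the plane the norm $|z|=\max(|z_1|/Z_1,|z_2|/Z_2)$. By rescaling and Gauss reduction, any lattice of determinant $\delta$ has a \emph{reduced basis} $v_1,v_2$, which satisfies
\begin{equation}\label{reduced}
|x_1v_1+x_2v_2|\asymp\max_i|x_i||v_i|,\qquad|v_1||v_2|\asymp\frac\delta{Z_1Z_2}.
\end{equation}

Suppose now that $Z_1,Z_2\ge1$ and $Z_1Z_2\asymp BDQ$. Given $w\in\Z^2$, write $\cL_k=\{z\in\Z^2:k\mid w\cdot z\}$. Consider the triples $(S,z,q)$ with $S\in\cS$, $z\in\Z^2$, $0<|z|\le1$ and $q\in\cQ$. There are at most $W^2$ of them. We make three definitions.
\begin{itemize}
\item $S$ is \emph{regular} if $\gcd(w_1,w_2,S)=1$ and every non-zero vector of $\cL_S$ has norm greater than $Q^{-4/5}$.
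\item $(S,z,q)$ is \emph{eligible} if $S$ is regular and $z\in\cL_S$. It is \emph{active} if, in addition, $w\not\equiv0\pmod q$ and $z\in\cL_q$.
\item $S$ and $S'$ are \emph{linked} if $S=db$ and $S'=db'$ with $d\in\cD$ and coprime $b,b'\in\cB$. In that case $d=(S,S')$, so $d,b,b'$ are determined.
\end{itemize}
If $(S,z,q)$ and $(S',z',q')$ are eligible and $S,S'$ are linked, then $z,z'$ lie in $\cL_d$, which has determinant $d$. So
\begin{equation}\label{nu}
\nu=\frac{\det(z,z')}d-bq+b'q'
\end{equation}
is an integer. Let $\bA_w$ be the real symmetric matrix, indexed by all the triples, whose entry is $E(\nu)$ when both triples are active, $S,S'$ are linked and $q\ne q'$, and is zero otherwise. We write $\|\cdot\|$ for the operator norm of a matrix and for the Euclidean norm of a vector.

\begin{lem}\label{matrix}
Let $U\ge TW$. Then $\|\bA_w\|\ll e^KL\Delta^{1/2}$ for all but $O(U^2W^{-14})$ of the integer vectors $w\in[-U,U]^2$.
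\end{lem}

\begin{proof}
Let $S$ be regular. By (\ref{reduced}), if a sublattice of $\cL_S$ has determinant $\delta$, then each of its cosets contains
\begin{equation}\label{count}
O(Q^{4/5}+BDQ/\delta)
\end{equation}
points with $|z|\le1$. So for given $S$ and $q$ there are $O(Q)$ eligible triples and $O(Q^{4/5})$ active ones. Each $S$ is linked to $O(B^2)$ numbers $S'$. In particular, every row of $\bA_w$ has at most $Q^2$ non-zero entries.

We first let $w$ be uniformly distributed modulo the least common multiple of all the numbers $Sq$. Fix $w$ modulo every $S\in\cS$. This determines the eligible triples, and leaves the residues of $w$ modulo the primes $q$ independent and uniform. Let $\Pi_q$ be the coordinate projection onto the active triples with last entry $q$. It depends only on $w$ modulo $q$. An eligible triple has $z\not\equiv0\pmod q$, for otherwise $z/q$ would be too short a vector of $\cL_S$. It is therefore active with probability at most $1/Q$.

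Fix also a partition $\cQ=\cQ_1\cup\cQ_2$. Let $\bB$ be the matrix whose rows are the eligible triples with $q\in\cQ_1$, whose columns are those with $q'\in\cQ_2$, and whose entry is $E(\nu)$ if $S,S'$ are linked and zero if not. We claim that, whatever values the projections take,
\begin{equation}\label{three}
\|\bB\|\ll Q,\qquad\|\Pi_q\bB\|^2+\|\bB\Pi_{q'}\|^2\ll\Delta Q,\qquad\|\Pi_q\bB\Pi_{q'}\|\ll1 .
\end{equation}

\emph{The first bound in \eqref{three}.} Consider the block of $\bB$ belonging to one linked pair $S,S'$. Its bilinear form at vectors $f,f'$ is
$$\int_{\mathfrak m}\sum_{z,z'}\e\Big(\frac{\theta\det(z,z')}d\Big)\Big(\sum_qf(z,q)\e(-\theta bq)\Big)\Big(\sum_{q'}f'(z',q')\e(\theta b'q')\Big)d\theta .$$
By Cauchy's inequality and Parseval's identity, the norm of the block is at most the supremum over $\theta\in\mathfrak m$ of the norm of the matrix $(\e(\theta\det(z,z')/d))_{z,z'}$.

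Since $b\cL_d\subset\cL_S$, the non-zero vectors of $\cL_d$ have norm $\gg Q^{-4/5}/B$. In a reduced basis of $\cL_d$, the coordinates of $z$ and $z'$ therefore satisfy $|x_i|,|x_i'|\le X_i$, where $X_1X_2\asymp BQ$ and $1\le X_i\ll BQ^{4/5}$. Also $\det(z,z')/d=\pm(x_1x_2'-x_2x_1')$. Our matrix is thus a submatrix of $\mathbf G\otimes\mathbf G^*$, where $\mathbf G=(\e(\pm\theta xx'))_{|x|\le X_1,\,|x'|\le X_2}$.

As $\theta\in\mathfrak m$, Dirichlet's theorem gives a reduced fraction within $r^{-2}$ of $\theta$ whose denominator $r$ satisfies $H<r\le Q/H$. By the usual estimate \cite[Chapter 25]{davenport},
$$\|\mathbf G\|^2=\|\mathbf G\mathbf G^*\|\ll\sum_{|x|\le2X_1}\min\Big(X_2,\frac1{\|\theta x\|_{\mathbb T}}\Big)\ll\Big(\frac{X_1}r+1\Big)(X_2+rL)\ll\frac{BQL}H .$$
There are $O(B^2)$ non-zero blocks in each row or column of blocks, so $\|\bB\|\ll B^3QL/H\ll Q$.

\emph{The other bounds in \eqref{three}.} We use Schur's test: the square of the norm is at most the largest absolute row sum times the largest absolute column sum. By symmetry we need not treat $\bB\Pi_{q'}$ separately. Write $\bB=\bB_0-\bB_1$, where $\bB_0$ has $1_{\nu=0}$ in place of $E(\nu)$.

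The entries of $\bB_1$ are $O(H^2/Q)$. A row or column has $O(B^2Q^2)$ non-zero entries, of which $O(B^2Q^{4/5})$ belong to active triples with a given last entry. Hence
$$\|\Pi_q\bB_1\|^2\ll B^4H^4Q^{4/5}\ll Q,\qquad\|\Pi_q\bB_1\Pi_{q'}\|\ll B^2H^2Q^{-1/5}\ll1 .$$

Next take a row $(S,z,q)$ of $\bB_0$. There are at most $\kappa|\cB|$ choices of $d,b,b'$. For each of them, $\nu=0$ requires that the homomorphism
$$\cL_{S'}\to\Z/b'\Z,\qquad z'\mapsto\det(z,z')/d,$$
take the value $bq$, which is a unit. If this happens at all, the map is onto, and $z'$ is confined to a coset of a sublattice of determinant $S'b'$. By (\ref{count}) there are $O(Q/B)$ choices of $z'$, and each determines $q'$. So the row sums of $\bB_0$ are $O(\Delta Q)$.

We now show that each column $(S',z',q')$ of $\Pi_q\bB_0$ has at most one non-zero entry. Suppose that $(S,z,q)$ and $(\tilde S,\tilde z,q)$ are active and both give $\nu=0$. Then
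$$\det(z,z')\equiv\det(\tilde z,z')\equiv-S'q'\not\equiv0\pmod q .$$
Modulo $q$, both $z$ and $\tilde z$ lie on the line orthogonal to $w$, and so $z\equiv\tilde z\pmod q$. Let $S'=db'=\tilde d\tilde b'$ be the factorisations given by the two links. Then $b'\tilde b'(z-\tilde z)/q$ lies in $\cL_{S'}$ and has norm at most $8B^2/Q$. Since $S'$ is regular, $z=\tilde z$. The equation $\det(z,z')=Sq-S'q'$ then gives $S=\tilde S$.

In the same way, each row of $\bB_0\Pi_{q'}$ has at most one non-zero entry. Thus $\|\Pi_q\bB_0\|^2\ll\Delta Q$ and $\|\Pi_q\bB_0\Pi_{q'}\|\le1$, which completes the proof of (\ref{three}).

\emph{The random submatrix.} The matrix Chernoff inequality \cite[Theorem 1.1]{tropp} implies the following. If $\mathbf Y_i$ are independent positive semidefinite matrices of order $k$, with $\|\mathbf Y_i\|\le\varrho$ and $\|\sum\E\mathbf Y_i\|\le\eta$, then
$$\mathbb P\Big(\Big\|\sum\mathbf Y_i\Big\|\ge t\Big)\le k(e\eta/t)^{t/\varrho}\qquad(t\ge\eta).$$
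Put $\Pi=\sum_{q\in\cQ_1}\Pi_q$ and $\Pi'=\sum_{q'\in\cQ_2}\Pi_{q'}$. Let $\bC$ be a fixed matrix of the same shape as $\bB$, and take $\mathbf Y_{q'}=\bC\Pi_{q'}\bC^*$. Outside an event of probability $W^2/n$ we obtain
\begin{equation}\label{chernoff}
\|\bC\Pi'\|^2\le e^2Q^{-1}\|\bC\|^2+L\max\|\bC\Pi_{q'}\|^2,
\end{equation}
the maximum being over all $q'$ and all possible values of $\Pi_{q'}$.

Apply this to $\bC=\bB$ and to each of the $O(Q^3)$ possible matrices $\bC=\Pi_q\bB$. By (\ref{three}), outside an event of probability $O(Q^3W^2/n)$ we have
$$\|\bB\Pi'\|^2\ll L\Delta Q,\qquad\max\|\Pi_q\bB\Pi'\|^2\ll\Delta+L .$$
Fix such a $\Pi'$. As $\Pi$ is independent of $\Pi'$, the transposed form of (\ref{chernoff}) gives $\|\Pi\bB\Pi'\|^2\ll L^2\Delta$ outside a further event of probability $W^2/n$. On the excluded events we still have $\|\Pi\bB\Pi'\|\le Q^2$. So (\ref{budget}) shows that
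$$\E\|\Pi\bB\Pi'\|^{2N}\le(C_1L^2\Delta)^N$$
for an absolute constant $C_1$.

If we extend each $\Pi\bB\Pi'$ by zeros and average over all partitions of $\cQ$, we obtain $\frac14\bA_w$. By convexity, and on averaging over the residues that were fixed,
\begin{equation}\label{trace}
\E\operatorname{tr}\bA_w^{2N}\le W^2\,\E\|\bA_w\|^{2N}\le W^2(16C_1L^2\Delta)^N .
\end{equation}

\emph{Passing to the box.} Expand the trace as a sum over closed walks of $2N$ triples in which consecutive numbers $S$ are linked. Each term is a number independent of $w$, multiplied by the indicator that all triples of the walk are active. This indicator is periodic in $w$ modulo the least common multiple of the numbers $Sq$ on the walk. Each step introduces at most one new factor $b'$ and one new prime $q'$, so this modulus is at most $4BD(4BQ)^{2N}\le WQ^{3N}$.

If $w$ is instead chosen uniformly from the integer points of $[-U,U]^2$, the mean of each indicator therefore changes by a factor $1+O(Q^{3N}/T)$. For any $w$, the absolute values of the terms sum to at most $W^2Q^{4N}$. By (\ref{budget}), the mean of the trace changes by $O(1)$.

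As $\|\bA_w\|^{2N}\le\operatorname{tr}\bA_w^{2N}$, Markov's inequality and (\ref{trace}) show that the proportion of $w$ in the box with $\|\bA_w\|^2>16C_1e^{2K}L^2\Delta$ is $\ll W^2e^{-2KN}\le W^{-14}$.
\end{proof}

\subsection{The determinant equation}

We now prove Proposition \ref{key}. Write $c=\alpha*\beta$ and $c'=\alpha'*\beta'$, and correspondingly $j=mk'$ and $j'=m'k$. By a \emph{point} we mean a triple $(q,m,k)$ with $q\in\cQ$, $M<m\le2M$, $1\le k\le n/M$ and $(mk,n)=1$. There are $O(Qn)$ points. Given $b,b'$, we call $(q,m,k)$ and $(q',m',k')$ a \emph{congruent pair} if
$$bqmk'\equiv b'q'm'k\pmod n,$$
and we then put
\begin{equation}\label{nu2}
\nu=\frac{bqmk'-b'q'm'k}n-bq+b'q' .
\end{equation}
The equation in (\ref{keysum}) says that $\nu=0$. Thus (\ref{keysum}) is a sum over coprime $b,b'$ and congruent pairs with $q\ne q'$ of
$$\alpha(m)\beta'(k)\,\alpha'(m')\beta(k')\Big(\int_{\mathfrak M}\e(\theta\nu)\,d\theta+E(\nu)\Big).$$
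Since $|\cS|\ge|\cD|$, any contribution of size $O(Qn)$ is acceptable.

\medskip\noindent\emph{The major arcs.} We combine cancellation in the sum over $q$ with a mean square, as in the method of Matom\"aki and Radziwi\l\l{} \cite{mr}. The terms with $q=q'$ may be included at a cost of
$$\ll H^2\sum_{b,b'}\ \sum_{\substack{j,j'\le2n\\ bj\equiv b'j'\ (\mathrm{mod}\ n)}}\tau(j)\tau(j')\ll B^2H^2nL^3 .$$
Fix $b,b'$ and $\theta=i/r+\vartheta$, where $r\le H$ and $|\vartheta|\le H/Q$. By Cauchy's inequality the sum over congruent pairs is at most $\|F\|\|F'\|$ in absolute value, where
$$F(\rho)=\sum_{qj\equiv\rho\ (\mathrm{mod}\ n)}c(j)\,\e\Big(\frac{\theta bq(j-n)}n\Big)\qquad(\rho\in\Z/n\Z),$$
and $F'$ is formed likewise from $c',b',-\theta$.

Partial summation in $q$ and $j$ removes $\e(\vartheta bq(j-n)/n)$ at the cost of a factor $O(B^2H^2)$ in the norm. The remaining phase depends only on $q$ modulo $r$ and on $qj$ modulo $nr$. Hence $\|F\|\ll B^2H^2r^{3/2}\max\|G\|$, where $G$ runs over the functions on $\Z/nr\Z$ of the form
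$$G(\rho)=\sum_{\substack{q\le t\\ q\equiv i'\ (\mathrm{mod}\ r)}}Y(q^{-1}\rho),\qquad Y(\rho)=\sum_{\substack{j\le t'\\ j\equiv\rho\ (\mathrm{mod}\ nr)}}c(j).$$
Note that $\|Y\|^2\ll nL^3$.

The units modulo $nr$ act by multiplication on functions on $\Z/nr\Z$, which split into orthogonal eigenspaces indexed by the characters $\chi$ modulo $nr$. Let $\mathfrak G$ be the group of units congruent to $1$ modulo $r$. If $\chi$ is non-trivial on $\mathfrak G$, then $\chi\psi$ is non-principal for every $\psi$ modulo $r$. By (\ref{primes}), the map $Y\mapsto G$ multiplies such an eigenspace by a scalar which is $O(Q^{9/10})$.

The projection $Y_0$ of $Y$ onto the other eigenspaces is its average over $\mathfrak G$. Now $Y$ is supported on residues coprime to $n$. Two such residues lie in the same orbit of $\mathfrak G$ exactly when they agree modulo $r$, and each orbit has $\varphi(nr)/\varphi(r)\ge\varphi(n)$ elements. So (\ref{adm}) gives $\|Y_0\|^2\le r(n/Q)^2/\varphi(n)$, and
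$$\|G\|^2\ll Q^{9/5}\|Y\|^2+Q^2\|Y_0\|^2\ll Q^{9/5}nL^3 .$$
The same argument applies to $F'$. Summing over $b,b'$ and integrating over $\mathfrak M$, we get a contribution $O(B^6H^9L^3Q^{4/5}n)$, which is acceptable.

\medskip\noindent\emph{Bad points.} Call $(q,m,k)$ \emph{bad} if there are integers $x,x'$, not both zero, with
\begin{equation}\label{bad}
kx\equiv qmx'\pmod n,\qquad|x|\le MQ^{1/4},\qquad|x'|\le nM^{-1}Q^{-3/4},
\end{equation}
and \emph{good} otherwise. Neither $x$ nor $x'$ can then vanish, and $|kx|,|qmx'|\le4nQ^{1/4}$. The number of bad points is therefore
$$\ll Q^{1/4}\sum_{l\le4nQ^{1/4}}\tau_3(l)^2\ll Q^{1/2}nL^8 .$$
We shall discard from the sum weighted by $E(\nu)$ all pairs containing a bad point, using $|E(\nu)|\le1_{\nu=0}+2H^2/Q$. By symmetry we may suppose that the first point $(q,m,k)$ is bad. Fix it, together with $x,x',b,b'$.

We first count the points $(q',m',k')$ with $q'\ne q$ and $\nu=0$. The equation $bq(n-mk')=b'q'(n-m'k)$ shows that $q'\mid n-mk'$ and $q\mid n-m'k$. In particular $q'\nmid k'$ and $q\nmid k$. Combining (\ref{bad}) with the congruence for the pair, we find that
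$$bxk'-b'q'm'x'=ln,\qquad|l|\le10BQ^{1/4},$$
for some integer $l$. Reducing modulo $q'$ and using $n\equiv mk'$, we get $q'\mid bx-lm$.

Suppose that $bx=lm$, so that $l\ne0$. Write $kx-qmx'=l_0n$, where $|l_0|\le5Q^{1/4}$. Then $m(kl-bqx')=bl_0n$, so $m\mid bl_0$. As $m>T$, this forces $l_0=0$. But then $q\mid kl$, which is impossible because $q\nmid k$ and $0<|l|<q$.

Thus $0<|bx-lm|\le n$, and there are $O(BQ^{1/4}L)$ choices for $q'$. Given $q'$, we must solve
$$(bqm)k'-(b'q'k)m'=(bq-b'q')n .$$
The greatest common divisor of $bqm$ and $b'q'k$ is coprime to $n$. It must therefore divide $bq-b'q'\ne0$, and so is at most $4BQ$. Hence $m'$ is determined to a modulus of size at least $M/4$, and there are $O(1)$ solutions. In all, the discarded pairs with $\nu=0$ number $O(B^3L^9Q^{3/4}n)$.

We next count all congruent pairs with a bad first point. Write $bqmk'-b'q'm'k=ln$, where now $|l|\le8BQ$, and let $\gamma=(bqm,b'k)$. Then $\gamma\mid l$, so there are $O(BQ/\gamma)$ non-zero values of $l$. Each determines $q'm'\le4QM$ modulo $bqm/\gamma$, which leaves $O(\gamma L)$ points $(q',m',k')$. For given $b,b'$, the total number of pairs with $l=0$ is at most $\sum_{j\le8BQn}\tau_3(j)^2\ll BQnL^8$. So there are $O(B^3L^9Q^{3/2}n)$ pairs altogether. With the weight $2H^2/Q$, their contribution is also acceptable.

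\medskip\noindent\emph{Good points.} Let $\Sigma$ be what remains, namely the sum weighted by $E(\nu)$ over pairs of good points. For each unit $\xi$ modulo $n$, consider the lattice and norm
$$\Gamma_\xi=\{(x,x')\in\Z^2:x\equiv\xi x'\ (\mathrm{mod}\ n)\},\qquad|(x,x')|_*=\max\Big(\frac{|x|}{16BDQM},\frac{M|x'|}n\Big).$$
Choose a basis $v_1,v_2$ of $\Gamma_\xi$ which is reduced for this norm and has $\det(v_1,v_2)=n$. By (\ref{reduced}) there are integral powers of two $Z_i\asymp1/|v_i|_*$ such that $Z_1Z_2\asymp BDQ$ and
$$|z|\le|z_1v_1+z_2v_2|_*\ll|z| .$$
Let $w=(w_1,w_2)$ consist of the first coordinates of $v_1,v_2$. These are coprime, because $\Gamma_\xi$ contains $(\xi,1)$ and $(n,0)$.

If $S\in\cS$ and $(q,m,k)$ is good, then the vector $(Sqm,k)$ lies in exactly one $\Gamma_\xi$. Write it as $z_1v_1+z_2v_2$. Then $0<|z|\le1$ and $w\cdot z=Sqm$. Moreover $S$ is regular for $w$. For otherwise $\Gamma_\xi$ would contain a non-zero vector $(Sx,x')$ with $x\ll MQ^{1/5}$ and $x'\ll nM^{-1}Q^{-4/5}$, and this would give a solution of (\ref{bad}). So $(S,z,q)$ is active. Given $\xi$, it determines $m$ and $k$.

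We need only consider those $\xi$ for which some triple arises in this way. For these, regularity applied to $(S,0)$ and $(0,S)$ gives $Z_i\le4BDQ^{4/5}$. Hence $Z_i\gg Q^{1/5}$ and $|v_i|_*\le1$. There are thus $O(L^2)$ possible pairs $(Z_1,Z_2)$. Also $|w_i|\le MW$, and the second coordinates of the $v_i$ are at most $n/M$ in absolute value.

Define vectors $f_\xi$ and $f_\xi'$ to be $\alpha(m)\beta'(k)$ and $\alpha'(m)\beta(k)$ on the triples that arise, and zero elsewhere. For any $d\in\cD$, two points form a congruent pair exactly when $(dbqm,k)$ and $(db'q'm',k')$ lie in the same $\Gamma_\xi$. In that case
$$n\det(z,z')=d(bqmk'-b'q'm'k),$$
so (\ref{nu}) and (\ref{nu2}) agree. Counting each term of $\Sigma$ once for every $d\in\cD$, we arrive at the identity
\begin{equation}\label{lift}
|\cD|\,\Sigma=\sum_\xi f_\xi^{\mathsf T}\bA_wf_\xi',
\end{equation}
in which $w$, $Z_1$ and $Z_2$ depend on $\xi$.

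Apply Lemma \ref{matrix} with $U=MW$ for each pair $(Z_1,Z_2)$. Since
$$\sum_\xi\|f_\xi\|\|f_\xi'\|\ll|\cS|Qn,$$
the terms of (\ref{lift}) for which $w$ is not exceptional contribute $O(e^KL\Delta^{1/2}|\cS|Qn)$.

Finally, let $\mathcal E$ be the set of exceptional $w$ with coprime coordinates, for one pair $(Z_1,Z_2)$. Then $|\mathcal E|\ll M^2W^{-12}$. Given $w$, the equation $\det(v_1,v_2)=n$ determines the pair of second coordinates up to an integer multiple of $w$, and the basis determines $\xi$. The number of $\xi$ concerned is therefore
$$\ll\sum_{w\in\mathcal E}\Big(1+\frac n{M\max(|w_1|,|w_2|)}\Big)\ll|\mathcal E|+\frac nM|\mathcal E|^{1/2}\ll nW^{-6}.$$
Each contributes at most $W^4$ to (\ref{lift}), so together the exceptional terms give $O(nL^2W^{-2})$. This completes the proof of Proposition \ref{key}.\qed

\subsection{A Lower Bound for $R(n)$}

By (\ref{Xsize}) and (\ref{sigma3}) we have $\Sigma_3\ll XL^6e^{-K/3}=o(X)$. With (\ref{sigma12}), this gives
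$$R(n)\ge X .$$
Proper prime powers contribute $O(n^{1/2}L)$ to $R(n)$, so $n-s$ is prime for at least $X/(2L)$ members $s$ of $\cN$. Since $\sigma\ge K^{-K}$, the bound (\ref{Xsize}) shows that
$$\frac X{2L}\ge n\exp(-L^{1/2}).$$
These $s$ are square-free and $y$-smooth, and the two choices of $u$ give the two values of $\mu(s)$. In view of (\ref{ysize}), Theorem \ref{main} holds for all $n$ beyond some absolute bound $n_0$.

For $2<n\le n_0$, Dudek's theorem \cite{dudek} provides a representation $n=p+s$ with $s$ square-free. As $\log\log3>0$, we may enlarge $C$ so that the bound in Theorem \ref{main} exceeds $n_0$ for every $n\ge3$. The theorem then holds for these $n$ as well.\qed

\begin{thebibliography}{99}

\bibitem{bakerharman} R. C. Baker and G. Harman. Shifted primes without large prime factors. \emph{Acta Arith.}, 83:331--361, 1998.

\bibitem{davenport} H. Davenport. \emph{Multiplicative Number Theory}. Springer, third edition, 2000.

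\bibitem{dudek} A. W. Dudek. On the sum of a prime and a square-free number. \emph{Ramanujan J.}, 42:233--240, 2017.

\bibitem{estermann} T. Estermann. On the representations of a number as the sum of a prime and a quadratfrei number. \emph{J. London Math. Soc.}, 6:219--221, 1931.

\bibitem{francislee} F. J. Francis and E. S. Lee. Additive representations of natural numbers. \emph{Integers}, 22:A14, 2022.

\bibitem{hathijohnston} S. Hathi and D. R. Johnston. On the sum of a prime and a square-free number with divisibility conditions. \emph{J. Number Theory}, 256:354--372, 2024.

\bibitem{hr} H. A. Helfgott and M. Radziwi\l\l. Expansion, divisibility and parity. arXiv:2103.06853.

\bibitem{jain} S. Jain. Sums of integers with small prime factors. arXiv:2611.21136.

\bibitem{lishen} N. Z. Li and Z. Shen. Improved sieve for the finite range of the $1+2$ Goldbach problem. arXiv:2612.02559.

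\bibitem{lichtman} J. D. Lichtman. Primes in arithmetic progressions to large moduli, and shifted primes without large prime factors. arXiv:2211.09641.

\bibitem{liu} B. Liu. Improved zero-free half-planes for the quasi-Riemann hypothesis. arXiv:2610.12234.

\bibitem{mr} K. Matom\"aki and M. Radziwi\l\l. Multiplicative functions in short intervals. \emph{Ann. of Math.}, 183:1015--1056, 2016.

\bibitem{mv} H. L. Montgomery and R. C. Vaughan. \emph{Multiplicative Number Theory I: Classical Theory}. Cambridge University Press, 2007.

\bibitem{oaipd} OpenAI. The Poisson--Dirichlet law for prime predecessors. Preprint, 24 September 2026, \texttt{github.com/openai/math}.

\bibitem{oaiqrh} OpenAI. The quasi-Riemann hypothesis: a zero-free half-plane $\operatorname{Re}s>7/8$. Preprint, 30 September 2026, \texttt{github.com/openai/math}.

\bibitem{oaismooth} OpenAI. Weighted dilation graphs, smooth shifted primes and totient fibers. Preprint, 24 September 2026, \texttt{github.com/openai/math}.

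\bibitem{pilatte} C. Pilatte. Improved bounds for the two-point logarithmic Chowla conjecture. arXiv:2310.19357.

\bibitem{rv} M. Rudelson and R. Vershynin. Sampling from large matrices: an approach through geometric functional analysis. \emph{J. ACM}, 54(4):Article 21, 2007.

\bibitem{shiu} P. Shiu. A Brun--Titchmarsh theorem for multiplicative functions. \emph{J. Reine Angew. Math.}, 313:161--170, 1980.

\bibitem{tropp} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.}, 12:389--434, 2012.

\end{thebibliography}

\end{document}
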